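\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm,top=2.8cm,bottom=2.8cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\sC}{{\mathcal C}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\A}{{\mathbb A}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\trd}{\operatorname{trdeg}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\divf}{\operatorname{div}}
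\newcommand{\ov}{\overline}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Rigidity for higher 0-cycles along rationally connected fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\emph{Abstract.}
Let $F$ be a field of transcendence degree at most $n+1$ over an algebraically closed field. We prove that a separably rationally connected fibration between smooth projective $F$-varieties induces an isomorphism on the Chow groups of 0-cycles with coefficients in $K^M_n$. The result holds integrally, in every characteristic, and with no condition on the singular fibers. The bound on the transcendence degree is sharp.
\end{quote}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:Intro}

Let $k$ be an algebraically closed field of exponential characteristic $p\ge 1$ and let $F$ be an extension of $k$. We write $K_n$ for Milnor $K$-theory. For a proper $F$-scheme $X$, the Chow group of 0-cycles with coefficients in $K_n$ is
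\[
\CH_0(X;K_n)=\operatorname{coker}\Big(\bigoplus_{x\in X_{(1)}}K_{n+1}(F(x))\xrightarrow{\partial}\bigoplus_{x\in X_{(0)}}K_n(F(x))\Big).
\]
This is $\CH_0(X)$ for $n=0$ and $SK_1(X)$ for $n=1$. If $X$ is smooth of dimension $d$, it is the higher Chow group $\CH^{d+n}(X,n)$.

These are the bi-degrees in which higher Chow groups have good comparison properties. Over a Henselian discrete valuation ring, restriction isomorphisms were proved by Saito and Sato \cite{SS}, by Kerz, Esnault and Wittenberg \cite{KEW} and by L\"uders \cite{Lu1}. Binda and Krishna \cite{BK} studied the case of an arbitrarily singular special fiber. All these results use finite coefficients prime to $p$. Integral statements are available for rationally connected varieties. Koll\'ar \cite{Ko04} proved one for smooth families with separably rationally connected special fiber, and L\"uders \cite{Lu2} studied its extension to higher Chow groups.

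Here we prove an integral comparison theorem for a family of rationally connected varieties over a base of any dimension, with arbitrary degenerations. By an \emph{SRC variety} we mean a smooth, projective, geometrically connected and separably rationally connected variety. A morphism $f\colon X\to Y$ of smooth projective $F$-schemes is an \emph{SRC fibration} if it is smooth with SRC fibers over a dense open subset $U\subset Y$ such that $f^{-1}(U)$ is dense in $X$.

\begin{thm}\label{thm:Main-1}
Let $n\ge 0$ and assume that $\trd_kF\le n+1$. Then every SRC fibration $f\colon X\to Y$ over $F$ induces an isomorphism
\[
f_*\colon \CH_0(X;K_n)\xrightarrow{\cong}\CH_0(Y;K_n).
\]
In particular, the norm map $\CH_0(X;K_n)\to K_n(F)$ is an isomorphism for every SRC variety $X$ over $F$.
\end{thm}

We compare this with earlier work. For $n=0$ and $Y=\Spec F$, surjectivity follows from the theorem of Graber, Harris and Starr \cite{GHS} and de Jong and Starr \cite{dJS}, and injectivity is a case of a question of Colliot-Th\'el\`ene \cite{CT10}. This special case is close to recent work on 1-cycles. Tian and Xu \cite{TX} prove the integral Hodge and Tate conjectures for 1-cycles on such varieties, together with the vanishing of the Griffiths group over $\mathbb C$ and of its $\ell$-primary part in general. Building on \cite{Ti}, it is shown in \cite[Corollary~1.4]{IHC} that $\CH_0(X)=\Z$ for rationally connected varieties over $k((t))$ in characteristic zero. We need the special case integrally and in all characteristics, so we include a proof.

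The main content of Theorem~\ref{thm:Main-1} is that $Y$ and $n$ are arbitrary. As far as we know, bijectivity for $n\ge1$ or $\dim Y\ge1$ was previously established only for special fibers. Examples are Severi--Brauer varieties, where $\CH_0(X;K_1)$ is $K_1$ of the algebra and the norm is the reduced norm \cite{MS}, and quadric fibrations over a curve \cite{CTS}. The theorem has the following consequences.

\begin{cor}\label{cor:MRC}
Assume that $k$ has characteristic zero and $\trd_kF\le n+1$. Let $X$ be a smooth projective geometrically connected $F$-variety, and let $Y$ be a smooth projective model of its maximal rationally connected quotient. Then $\CH_0(X;K_n)\cong\CH_0(Y;K_n)$.
\end{cor}

\begin{cor}\label{cor:one}
Let $S$ be a separated $k$-scheme of finite type, with arbitrary singularities. Let $g\colon\sX\to S$ be smooth and projective with SRC fibers. Then the sequence
\[
\bigoplus_{s\in S(k)}\CH_1(\sX_s)\to\CH_1(\sX)\xrightarrow{g_*}\CH_1(S)\to0
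\]
is exact.
\end{cor}

The passage from $n=0$ to all $n$ does not use rational connectedness. It is a general principle, which is our second result. We call a field \emph{one-dimensional} if it is finitely generated of transcendence degree at most one over an algebraically closed subfield.

\begin{thm}\label{thm:Main-2}
Let $F$ be finitely generated over $k$ and let $f\colon X\to Y$ be a morphism of proper $F$-schemes. Assume that $f_*\colon\CH_0(X_L)\to\CH_0(Y_L)$ is bijective for every one-dimensional field $L\supset F$. Then $f_*\colon\CH_0(X;K_n)\to\CH_0(Y;K_n)$ is bijective for every $n\ge0$ with $\trd_kF\le n+1$.
\end{thm}

This applies to special fibers which need not be separably rationally connected.

\begin{cor}\label{cor:special}
Let $A$ be a complete discrete valuation ring with residue field $k$ and let $S$ be a smooth $A$-scheme. Let $\sX\to S$ be smooth and projective, with SRC fibers over the generic fiber of $S$. Let $X$ be its fiber over an $F$-point of $S_k$, where $\trd_kF\le n+1$. Then the norm map $\CH_0(X;K_n)\to K_n(F)$ is an isomorphism.
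\end{cor}

For instance, this covers all smooth Fano complete intersections in positive characteristic.

\begin{remk}\label{remk:sharp}
The bound on the transcendence degree cannot be improved. Let $p\neq2$, let $F=k(a,b,t_1,\dots,t_n)$ and let $X$ be the conic of the quaternion algebra $(a,b)$. The image of the norm map is annihilated by $(a,b)$ in $H^{n+2}(F,\Z/2)$. Hence it does not contain $\{t_1,\dots,t_n\}$.

Our method needs an algebraically closed field of constants. It covers the Henselization of a function field at a valuation. It does not cover $p$-adic fields or their maximal unramified extensions, and we prove nothing about the conjectures on 0-cycles over those fields.
\end{remk}

We now describe the proofs and their sources. Attaching rational curves to a multisection and degenerating it as a cover of the base is the method of \cite{GHS} and \cite{dJS}. It was applied to cycles by Tian and Zong \cite{TZ}; see also \cite{KT}. We apply it to a path joining two sections. The idea of treating the entries of a symbol as constants appears in Izquierdo's work \cite{Iz} on the surjectivity of norms for Fano hypersurfaces. To obtain injectivity, we combine it with Hilbert's Theorem~90 to construct a canonical lift of every symbol, and we show that these lifts commute with residues.

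The deformation theory is collected in \S~\ref{sec:Combs}. The case $n=0$ of Theorem~\ref{thm:Main-1} is proved in \S~\ref{sec:Curves}, and Theorem~\ref{thm:Main-2} in \S~\ref{sec:Milnor}. The remaining statements are deduced in \S~\ref{sec:End}.

\section{Combs over a base}\label{sec:Combs}

In this section we attach a 0-cycle class on a generic fiber to a section over a nodal special fiber. We also construct the models that will be used at the places of bad reduction.

\subsection{Setting}\label{sec:setting}
Let $B$ be a smooth projective connected curve over $k$, let $F=k(B)$, and let $X$ be an SRC variety over $F$. Let $B^\circ\subset B$ be a dense open subset over which $X$ has a smooth projective model $\sX$ with SRC fibers. Put $\sZ=\sX\times\P^1$.

Let $R\supset k$ be a Henselian discrete valuation ring with residue field $k$, and let $\Omega$ be an algebraic closure of its fraction field. We fix the following data.
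\begin{enumerate}
\item A flat projective $R$-curve $\sC$ with smooth generic fiber and connected nodal special fiber $\sC_0$.
\item A dominant $k$-morphism $\sC\to B$ such that the inverse image $\sC^\circ$ of $B^\circ$ meets every component of $\sC_0$.
\item A smooth separated algebraic space $\sW\to\sC$ of finite type which is equal to $\sZ\times_{B^\circ}\sC^\circ$ over $\sC^\circ$.
\end{enumerate}
We write $\sW_0$ for the special fiber of $\sW$, and $L\supset F$ for the function field of $\sC_\Omega$.

\begin{defn}
Let $c\in\sC^\circ$ be a smooth closed point of $\sC_0$ with image $b\in B^\circ$. A \emph{tooth} over $c$ is the graph, in $\sW_c=\sX_b\times\P^1$, of a very free morphism $\gamma\colon\P^1\to\sX_b$. A \emph{comb} is the reduced union of a section of $\sW_0\to\sC_0$, called the \emph{handle}, and finitely many teeth which meet the handle and lie over distinct points.
\end{defn}

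A comb $D$ is regularly embedded in $\sW_0$. We call it \emph{unobstructed} if its normal bundle $N_D$ satisfies $H^1(D,N_D)=0$. The next lemma is standard.

\begin{lem}\label{lem:teeth}
Every comb becomes unobstructed after adding suitable teeth, which can be chosen away from any given finite subset of $\sC_0$. An unobstructed comb remains so after adding teeth.
\end{lem}

\begin{proof}
Let $\sE$ be the restriction of $N_D$ to the handle, viewed as a bundle on $\sC_0$. The restriction of $N_D$ to a tooth contains the globally generated normal bundle of that tooth, with torsion cokernel. Hence $H^1(D,N_D)=H^1(\sC_0,\sE)$. This group is dual to $\operatorname{Hom}(\sE,\omega_{\sC_0})$.

Adding a tooth over $c$ enlarges $\sE$ by allowing a simple pole at $c$ in the tangent direction of the tooth \cite[Lemma~2.6]{GHS}. It therefore replaces $\operatorname{Hom}(\sE,\omega_{\sC_0})$ by the subspace of maps which kill this direction. A nonzero map is nonzero at a general point of some component of $\sC_0$. So it suffices to show that the tangent directions of the teeth through a point $(w,v)\in\sX_b\times\P^1$ span the tangent space.

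There is a very free $\gamma$ with $\gamma(v)=w$ by \cite[IV.3.9]{Ko96}. Since $H^1(\P^1,\gamma^*T_{\sX_b}(-2))=0$, the derivatives $\gamma'(v)$ of such maps fill a nonempty open subset of $T_w\sX_b$. Thus the vectors $(\gamma'(v),1)$ span.
\end{proof}

\subsection{The class of a comb}

\begin{prop}\label{prop:Phi}
One can attach a class $\Phi(D)\in\CH_0(X_L)$ to every comb $D$ so that the following hold.
\begin{enumerate}
\item $\Phi$ is constant in proper flat families of combs over a connected $k$-variety.
\item If the handle of $D$ is the special fiber of a section $\tau$ of $\sW\to\sC$, then $\Phi(D)$ is the class of the point of $X(L)$ defined by $\tau$.
\end{enumerate}
\end{prop}

\begin{proof}
The Hilbert functor of $\sW/R$ is an algebraic space, locally of finite type over $R$ \cite{Ar}. Let $H$ be the open subspace where it is smooth over $R$ and where the subscheme maps isomorphically to $\sC$ over a fiberwise dense open subset. Unobstructed combs are $k$-points of $H$. An $\Omega$-point of $H$ defines a point of $X(L)$, and hence a class in $\CH_0(X_L)$.

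We first show that this class is constant along any morphism $T\to H_\Omega$ from a smooth connected $\Omega$-curve. Let $\ov T$ be the smooth compactification of $T$. The family gives a morphism $\ov T_L\to X_L$ which sends each $t\in T(\Omega)$ to the corresponding point of $X(L)$. The group $\operatorname{Pic}^0(\ov T)$ is divisible. On the other hand, the degree zero part of $\CH_0(X_L)$ has finite exponent, by the decomposition of the diagonal \cite[Proposition~11]{CT05}. So the map from the first group to the second is zero.

Now let $H'\to H$ be \'etale, with $H'$ a connected affine scheme whose special fiber is nonempty. Then $H'$ is irreducible and has an $R$-point, so $H'_\Omega$ is irreducible. Hence all $R$-points of $H'$ have the same class. Every $R$-point of $H$ whose reduction lies in the image of $H'$ lifts to $H'$. It follows that the class of an $R$-point of $H$ depends only on its reduction, and that this defines a locally constant function $\Phi$ on the closed points of the special fiber of $H$.

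We next observe that teeth can be carried along any deformation. Let $T$ be $\Spec R$ or the Henselization of a $k$-variety at a closed point. Let $D_T$ be a flat deformation of a comb $D$ over $T$, and let $D'$ be obtained from $D$ by adding a tooth $\gamma$ over $c$. The map $D_T\to\sC_T$ is an isomorphism near $c$. Choose a $T$-point of $\sC_T$ through $c$, and let $(w,v)\in\sZ(T)$ be the point of $D_T$ above it. As $H^1(\P^1,\gamma^*T_{\sX_b}(-1))=0$, the map $\gamma$ deforms over $T$ to a map sending $v$ to $w$. The union of its graph with $D_T$ is a flat deformation of $D'$.

Taking $T=\Spec R$, we get $\Phi(D)=\Phi(D')$ for unobstructed combs $D\subset D'$. For an arbitrary comb $D$, we put $\Phi(D)=\Phi(D')$, where $D'\supset D$ is unobstructed. Given two choices $D'$ and $D''$, Lemma~\ref{lem:teeth} provides a third one $D'''$ such that $D'\cup D'''$ and $D''\cup D'''$ are unobstructed combs. Thus $\Phi(D)$ is well defined.

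To prove (1), add teeth to one member of the family to make it unobstructed, and carry them over an \'etale neighborhood in the base. The nearby members are again unobstructed combs, and $\Phi$ is locally constant on those. To prove (2), choose an unobstructed $D'\supset D$ and carry all its teeth along $\tau$.
\end{proof}

\subsection{A smooth model along a line}
The following lemma takes the place of resolution of singularities.

\begin{lem}\label{lem:model}
Let $O$ be a discrete valuation ring with fraction field $K$. Let $V$ be a smooth projective $K$-variety and let $h\colon\A^1_K\to V$ be a morphism. Then there is a smooth separated $O$-scheme $W$ of finite type, with generic fiber $V\times\P^1$, such that the graph of $h$ extends to a morphism $\A^1_O\to W$.
\end{lem}

\begin{proof}
Write $\A^1_K=\Spec K[u]$ and $d=\dim V$. As $h^*\sO(1)$ is trivial, some section of $\sO(1)$ on $V\times\A^1$ has no zero on the graph. So the graph has an affine open neighborhood $V'\subset V\times\A^1$. Write $V'=\Spec K[u,w_1,\dots,w_N]/I$, with the graph given by $w=0$.

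Since $V'$ is smooth over $\A^1$, the linear parts of the elements of $I$ form a direct summand of $K[u]^N$ of rank $r=N-d$. After a $K[u]$-linear change of coordinates, there are $G_1,\dots,G_r\in I$ with $G_i\equiv w_i$ modulo $(w)^2$. They define $V'$ near the graph. Hence there is $e\equiv1$ modulo $(w)$ with $eI\subset(G_1,\dots,G_r)$.

Let $t$ be a uniformizer and substitute $w=t^mw'$ with $m\gg0$. Then $G_i'=t^{-m}G_i$ and $e$ lie in $O[u,w']$, and they are congruent to $w_i'$ and $1$ modulo $t$. The scheme $\Spec O[u,w',1/e]/(G_1',\dots,G_r')$ is therefore smooth over $O$. Its generic fiber is $V'_e$, and $w'=0$ extends the graph. We obtain $W$ by gluing it to $V\times\P^1$ along $V'_e$. The result is separated because $V'_e$ is the whole generic fiber of the affine piece.
\end{proof}

\section{Zero-cycles over one-dimensional fields}\label{sec:Curves}

We now prove the case $n=0$ of Theorem~\ref{thm:Main-1}. We use two known results. The first is that an SRC variety over a one-dimensional field has a rational point \cite{GHS}, \cite{dJS}. The second is due to Koll\'ar (\cite[Theorem~3]{Ko03}; see also \cite[Theorem~16]{Ko04}). If $x,y$ are rational points of an SRC variety over a field, then the smooth scheme of very free morphisms $\gamma$ from $\P^1$ with $\gamma(0)=x$ and $\gamma(1)=y$ has a geometrically irreducible component. Note that this assertion is unaffected by passing to the perfect closure of the field.

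\subsection{The absolute case}

\begin{prop}\label{prop:absolute}
Let $X$ be an SRC variety over a one-dimensional field $F$. Then $\deg\colon\CH_0(X)\to\Z$ is an isomorphism.
\end{prop}

\begin{proof}
The case of an algebraically closed field is clear, so we may assume that $F=k(B)$. The variety $X$ has a rational point, and finite extensions of $F$ are one-dimensional. It therefore suffices to show that any two points $x,y\in X(F)$ are rationally equivalent.

\smallskip
\emph{Step 1: a cover of $B$.} Let $M$ be a geometrically irreducible component as in Koll\'ar's theorem. Choose a point $h\in M(F')$ over a finite separable extension $F'=k(C)$, where $C$ is smooth and projective. If $F'=F$, we are done. Otherwise write $F'=F(\theta)$, and let $Q(z)$ be the minimal polynomial of $\theta$. It has degree at least two.

Choose a nonempty finite set $\Sigma\subset B$ such that the following hold over $B^\circ=B\setminus\Sigma$.
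\begin{enumerate}
\item $X$ has a model $\sX$ as in \S~\ref{sec:setting}.
\item $M$ extends to a scheme $\sM\to B^\circ$ with irreducible closed fibers, whose points over $b$ are very free maps to $\sX_b$ sending $0,1$ to $x(b),y(b)$.
\item The coefficients of $Q$ are regular, and $Q(0)$ and the discriminant of $Q$ are units. Thus $C^\circ=C\times_BB^\circ$ is the curve $Q(z)=0$ in $B^\circ\times\A^1$.
\item $h$ extends to a morphism $C^\circ\to\sM$, which we write as $c\mapsto\gamma_c$.
\end{enumerate}

\smallskip
\emph{Step 2: a pencil of covers.} By Riemann--Roch, there is $a\in F^\times$ with only simple poles which vanishes on $\Sigma$ to as high an order as we wish. Let $\sC^{(1)}$ be the normalization of the closure in $B\times\P^1_z\times\A^1_s$ of the $F$-curve
\begin{equation}\label{eqn:pencil}
Q(z)+saz=0.
\end{equation}
Its function field is $F(z)$, with $s=-Q(z)/(az)$.

Over $B^\circ$ this closure is already a smooth surface. Near a pole $b$ of $a$ its equation is $tQ(z)+sz=0$, where $t=1/a$. So the fiber $s=0$ over $B^\circ$ is the nodal union of $C^\circ$ and the lines $\Gamma_b=\{b\}\times\P^1$, one for each pole $b$.

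We claim that the family is locally trivial near $\Sigma$. Let $b_0\in\Sigma$ have local parameter $t$. Let $O$ be the Henselization of $B\times\A^1$ at $(b_0,0)$, and let $O'=O\otimes_{\sO_B}\sO_C$. Substitute $z=\theta+t^N\epsilon$ in \eqref{eqn:pencil} and divide by $t^NQ'(\theta)$. If $N\gg0$ and $\ord_{b_0}(a)\gg N$, we get a polynomial in $O'[\epsilon]$ which is congruent to $\epsilon$ modulo $t$ and whose constant term is divisible by $s$. By Hensel's lemma it has a root $\epsilon\in sO'$. For $N\gg0$, the matrix expressing the first $\deg Q$ powers of $\theta+t^N\epsilon$ in terms of those of $\theta$ has entries in $O$ and is the identity modulo $t$. Hence
\[
O[1/t][z]/(Q(z)+saz)\cong O'[1/t],\qquad z\mapsto\theta+t^N\epsilon .
\]
The surface $\sC^{(1)}$ is finite over $B\times\A^1$ near $(b_0,0)$, and $O'$ is normal. So its base change to $O$ is $\Spec O'$. This proves the claim, and shows that the whole fiber $s=0$ is $C\cup\bigcup_b\Gamma_b$.

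Let $R$ be the Henselization of $k[\sqrt s]$ at the origin, so that $\Omega$ is an algebraic closure of $k(s)$. Let $\sC$ be the blow-up of $\sC^{(1)}_R$ at the nodes of its special fiber. Each node is a point $c\in C$ above a pole $b$, and it is replaced by a reduced component $E_c\cong\P^1$. We choose a coordinate $v$ on $E_c$ such that $E_c$ meets $\Gamma_b$ at $v=0$ and $C$ at $v=1$. The curve $\sC$ satisfies (1) and (2) of \S~\ref{sec:setting}.

\smallskip
\emph{Step 3: the space $\sW$.} Apply Lemma~\ref{lem:model} at the points of $C\setminus C^\circ$. We get a smooth separated scheme $W\to C$ extending $\sZ\times_{B^\circ}C^\circ$, and a $C$-morphism
\[
g\colon C\times\A^1\to W,\qquad g(c,u)=(\gamma_c(u),u)\quad\text{for }c\in C^\circ .
\]
By Step 2, the closed points of $\sC\setminus\sC^\circ$ have an \'etale neighborhood $\sC'\to\sC$ with a $B$-morphism $r\colon\sC'\to C$ which is the natural map on the special fiber. Since $\sC\setminus\sC^\circ$ is finite over the Henselian ring $R$, we may shrink $\sC'$ so that $\sC'\to\sC$ is an isomorphism over $\sC\setminus\sC^\circ$.

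The schemes $r^*W$ and $\sZ\times_{B^\circ}\sC^\circ$ agree over $\sC'\times_\sC\sC^\circ$, because $r$ is a $B$-morphism. By \'etale descent they glue to an algebraic space $\sW$ as in \S~\ref{sec:setting}, whose restriction to $C$ is $W$. The points $(x,0)$ and $(y,1)$ of $X\times\P^1$ extend to sections $\tau_x$ and $\tau_y$ of $\sW\to\sC$. Over $\sC'$ these are the pull-backs of $g(-,0)$ and $g(-,1)$.

\smallskip
\emph{Step 4: a path of combs.} We construct three connected families of combs. For a map $\gamma\colon\P^1\to\sX_b$, write $\hat\gamma(v)=(\gamma(v),v)$.

For $u\in\A^1\setminus\{0\}$, consider the section of $\sW_0\to\sC_0$ given by
\[
g(-,u)\ \text{on }C,\qquad \hat\gamma_c(uv)\ \text{on }E_c,\qquad (x(b),0)\ \text{on }\Gamma_b .
\]
As $u\to0$, the curve $v'=uv$ in $\P^1\times\P^1$ degenerates to $\{v'=0\}\cup\{v=\infty\}$. So these sections extend to a flat family of combs over $\A^1$. Its member at $u=0$ has the special fiber of $\tau_x$ as its handle, and the teeth $\gamma_c$ over the points $\infty\in E_c$.

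In the member at $u=1$, we may replace each $\gamma_c$ by any point of $\sM_b$, where $b$ is the image of $c$. This gives a second family of sections, parametrized by a product of irreducible varieties. Choose one point $\gamma_b\in\sM_b$ for each pole $b$, and move to the member in which $\gamma_c$ is replaced by $\gamma_b$ for all $c$ above $b$.

This is the member at $u=1$ of the third family
\[
g(-,1)\ \text{on }C,\qquad \hat\gamma_b(1-u(1-v))\ \text{on }E_c,\qquad \hat\gamma_b(1-u)\ \text{on }\Gamma_b .
\]
As before, it extends to $u=0$, where the handle is the special fiber of $\tau_y$. Proposition~\ref{prop:Phi} now gives $[x]=[y]$ in $\CH_0(X_L)$, where $L=F(z)\otimes_{k(s)}\Omega$.

\smallskip
\emph{Step 5: specialization.} The equality $[x]=[y]$ already holds over the field $L'=F(z)\otimes_{k(s)}E$ for some finite extension $E/k(s)$. The discrete valuation ring $F[z]_{(z)}$ has residue field $F$, and $1/s$ is a uniformizer. The places of $E$ above $s=\infty$ have residue field $k$. Tensoring over $k[1/s]$ with the ring of one of these places, we get a discrete valuation ring which contains $F$, has fraction field $L'$ and has residue field $F$. The specialization map \cite[\S~20.3]{Fu} gives $[x]=[y]$ in $\CH_0(X)$.
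\end{proof}

\subsection{The case of a fibration}

\begin{prop}\label{prop:fibration}
Let $f\colon X\to Y$ be an SRC fibration over a one-dimensional field $F$. Then $f_*\colon\CH_0(X)\to\CH_0(Y)$ is an isomorphism.
\end{prop}

\begin{proof}
We may assume that $F$ is finitely generated of transcendence degree at most one over $k$. Let $U\subset Y$ be as in the definition of an SRC fibration. We use the moving lemma for the cycle complex of a smooth projective variety, in degrees $0$ and $1$ \cite[Part~I, II.3.5.14]{Le}. It presents $\CH_0(Y)$ as the quotient of the group $Z_0(U)$ of 0-cycles on $U$ by the cycles $\phi_*\divf(g)$. Here $\phi\colon C\to Y$ is a morphism from a regular proper integral curve whose image meets $U$, and $g\in F(C)^\times$ is a unit at every point outside $\phi^{-1}(U)$.

For a closed point $y\in U$, Proposition~\ref{prop:absolute} shows that $\CH_0(X_y)$ has a unique class of degree one over $F(y)$. Sending $y$ to this class defines $\sigma\colon Z_0(U)\to\CH_0(X)$. We have $f_*\sigma(y)=[y]$, and $\sigma(f_*z)=[z]$ for every 0-cycle $z$ on $f^{-1}(U)$. Such cycles generate $\CH_0(X)$. So it suffices to write every relation $\phi_*\divf(g)$ as $f_*z$, where $z$ is supported on $f^{-1}(U)$ and is rationally trivial on $X$.

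We may assume that $g\notin k$. Put $M=F(C)$ and $P=k(g)$. The residue fields of $M\otimes_P\ov P$ are one-dimensional, so $X\times_Y\Spec M$ has a point over each of them. Hence there is a finite normal extension $E/P$ such that it has a point over every residue field $M_i$ of $M\otimes_PE$. These points give morphisms $\phi_i\colon C_i\to X$ lifting $\phi$, where $C_i$ is the normalization of $C$ in $M_i$.

By Tsen's theorem, $g=N_{E/P}(\xi)$ for some $\xi\in E^\times$. Let $S$ be the finite set of nontrivial places of $P$ induced by the points outside $\phi^{-1}(U)$. We can arrange that $\xi$ is a unit at all places above $S$. Indeed, $G=\operatorname{Aut}(E/P)$ permutes the places $w$ above a given $v\in S$ transitively, and $\sum_w w(\xi)=v(g)=0$. By weak approximation, we can thus cancel all the $w(\xi)$ by multiplying $\xi$ with elements $\tau(e)/e$, where $\tau\in G$ and $e\in E^\times$. This does not change the norm.

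Let $l_i$ be the length of the local ring of $M\otimes_PE$ with residue field $M_i$. Then $z=\sum_il_i\,\phi_{i*}\divf(\xi)$ is supported on $f^{-1}(U)$, and $f_*z=\phi_*\divf(g)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:Main-2}}\label{sec:Milnor}

Throughout this section, $f\colon X\to Y$ satisfies the hypothesis of Theorem~\ref{thm:Main-2}. Fields are finitely generated over $k$, except for those obtained from algebraic closures.

We use that $L\mapsto\bigoplus_n\CH_0(X_L;K_n)$ is a cycle module over $F$ and that $f_*$ is a morphism of cycle modules \cite[\S~7]{Ro}. So these groups have restrictions, norms, residues and an action of $K_*$. They obey the rules of \cite[\S~1]{Ro} and the reciprocity law on proper curves \cite[Proposition~2.2]{Ro}. They vanish for $n<0$. Hence, for a discrete valuation $w$ of geometric type over $F$, we have
\begin{equation}\label{eqn:Leibniz}
\partial_w(\xi\cdot z)=\partial_w(\xi)\cdot s_w(z)\qquad(\xi\in K_*(L),\ z\in\CH_0(X_L)),
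\end{equation}
where $s_w$ is the specialization map. We omit restriction maps from the notation.

Let $\Lambda$ be a finite $L$-algebra whose local rings have residue fields $L_i$ and lengths $l_i$. A class over $\Lambda$ will mean a family of classes over the $L_i$, and we put $N_{\Lambda/L}=\sum l_iN_{L_i/L}$. With this convention, norms commute with arbitrary extensions of the base field.

\subsection{Norms in Milnor $K$-theory}
We need two known theorems. The first is Hilbert's Theorem~90: for a cyclic extension $E/P$ of prime degree with generator $\tau$, the kernel of $N_{E/P}$ on $K_n(E)$ is $(1-\tau)K_n(E)$. In degree prime to $p$ this follows from the norm residue theorem (see \cite[Chapter~3]{HW}), and in degree $p$ it is due to Izhboldin \cite{Izh}. The second is that Milnor $K$-groups have no $p$-torsion in characteristic $p>0$ \cite{Izh}.

\begin{lem}\label{lem:norm}
Assume that $\trd_kP\le n$, and let $E/P$ be a finite extension.
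\begin{enumerate}
\item The norm $K_n(E)\to K_n(P)$ is surjective, and $K_{n+1}(P)$ is divisible.
\item If $E/P$ is normal with automorphism group $G$, the norm induces an isomorphism $K_n(E)_G\cong K_n(P)$.
\end{enumerate}
\end{lem}

\begin{proof}
We prove surjectivity by induction on $n$, the case $n=0$ being trivial. Let $a_1,\dots,a_n\in P^\times$. Choose $P_1\subset P$ containing $a_1,\dots,a_{n-1}$, with $\trd_kP_1\le n-1$ and $\trd_{P_1}P\le1$. The residue fields of $P\otimes_{P_1}\ov{P_1}$ are $C_1$ fields, so the norm maps of all their finite extensions are surjective. We can therefore find a finite extension $E_1/P_1$ such that, in each residue field $Q_i$ of $P\otimes_{P_1}E_1$, the element $a_n$ is a norm from a compositum $Q_iE$. By induction, $\{a_1,\dots,a_{n-1}\}=N_{E_1/P_1}(\xi)$ for some $\xi$. Then
\[
\{a_1,\dots,a_n\}=\sum_il_iN_{Q_i/P}(\xi\cdot\{a_n\}),
\]
and each term is a norm from $E$ by the projection formula. Applying surjectivity to $E=P(\sqrt[m]{a_{n+1}})$ shows that $\{a_1,\dots,a_{n+1}\}$ is divisible by $m$.

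We turn to (2). The extension $E^G/P$ is purely inseparable. The kernel of its norm map is killed by a power of $p$, so it vanishes. We may thus assume that $E/P$ is Galois. If $G$ is solvable, the claim follows by induction on $|G|$ from (1) and Hilbert's Theorem~90.

In general, let $H$ be a Sylow subgroup of $G$ and suppose that $N_{E/P}(\xi)=0$. The transfer of $\xi$ to $K_n(E)_H\cong K_n(E^H)$ is the restriction of $N_{E/P}(\xi)$, so it is zero. Hence $[G:H]\,\xi=0$ in $K_n(E)_G$. These indices have greatest common divisor one.
\end{proof}

\subsection{Canonical lifts}

\begin{defn}
A pair of fields $P\subset L$ with $F\subset L$ is \emph{$n$-admissible} if $\trd_kP\le n$ and $\trd_PL\le1$. We do not require $P$ to contain $F$.
\end{defn}

If $\trd_kL\le n+1$, then any $n$ elements of $L$ lie in a subfield $P$ such that $P\subset L$ is $n$-admissible.

Fix an $n$-admissible pair $P\subset L$ and a point $y\in Y(L)$. For a finite extension $E/P$, a \emph{lift of $y$ over $E$} is a 0-cycle class $z$ on $X$ over $L\otimes_PE$ with $f_*z=[y]$. The ring $L\otimes_P\ov P$ has finitely many residue fields, and they are one-dimensional. By the hypothesis on $f$, lifts exist for large $E$, and any two lifts become equal after enlarging $E$.

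\begin{prop}\label{prop:pairing}
There is a unique homomorphism $\la-,y\ra_{L/P}\colon K_n(P)\to\CH_0(X_L;K_n)$ such that
\begin{equation}\label{eqn:pairing}
\la N_{E/P}(\xi),y\ra_{L/P}=N_{L\otimes_PE/L}(\xi\cdot z)
\end{equation}
for every finite extension $E/P$, every lift $z$ of $y$ over $E$ and every $\xi\in K_n(E)$. It has the following properties.
\begin{enumerate}
\item $f_*\la\alpha,y\ra=\alpha\cdot[y]$. If $[y]=f_*z$ with $z\in\CH_0(X_L)$, then $\la\alpha,y\ra=\alpha\cdot z$.
\item If $L'/L$ is finite, then $\la\alpha,y\ra_{L'/P}$ is the restriction of $\la\alpha,y\ra_{L/P}$.
\item If $P'/P$ is finite and $L\otimes_PP'$ has residue fields $L_i$ and lengths $l_i$, then
\[
\la N_{P'/P}(\alpha'),y\ra_{L/P}=\sum_il_iN_{L_i/L}\la\alpha',y\ra_{L_i/P'}.
\]
\item If $P\subset P'\subset L$ with $P'/P$ finite, then $\la\alpha,y\ra_{L/P'}=\la\alpha,y\ra_{L/P}$ for $\alpha\in K_n(P)$.
\end{enumerate}
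\end{prop}

\begin{proof}
Write $\lambda_{E,z}(\xi)$ for the right side of \eqref{eqn:pairing}. For a finite extension $E'/E$, base change and the projection formula give
\begin{equation}\label{eqn:enlarge}
\lambda_{E',z}=\lambda_{E,z}\circ N_{E'/E}.
\end{equation}
Two lifts over $E$ agree over some $E'$, and $N_{E'/E}$ is surjective by Lemma~\ref{lem:norm}(1). Hence $\lambda_{E,z}$ does not depend on $z$.

Suppose that $E/P$ is normal with group $G$. Then $G$ permutes the lifts, and $\lambda_{E,z}(\tau\xi)=\lambda_{E,\tau^{-1}z}(\xi)$ for $\tau\in G$. So $\lambda_{E,z}$ factors through $K_n(E)_G$, which is $K_n(P)$ by Lemma~\ref{lem:norm}(2). By \eqref{eqn:enlarge}, the resulting map is independent of $E$ and satisfies \eqref{eqn:pairing} for all $E$, normal or not.

The four properties follow from \eqref{eqn:pairing}. For (1), apply $f_*$, respectively take $E=P$. For (2), use base change. For (3), choose $E\supset P'$, write $\alpha'=N_{E/P'}(\xi)$ and use the transitivity of norms. For (4), write $\alpha=N_{E/P}(\xi)$. The image of $\alpha$ in $K_n(P')$ is $\sum_jm_jN_{E_j/P'}(\xi)$, where the $E_j$ and $m_j$ are the residue fields and lengths of $P'\otimes_PE$. Now apply \eqref{eqn:pairing} to each $E_j/P'$ and use $L\otimes_PE=L\otimes_{P'}(P'\otimes_PE)$.
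\end{proof}

\begin{lem}\label{lem:indep}
Let $n\ge1$, let $\trd_kL\le n+1$, and let $a_1,\dots,a_n\in L^\times$. Then
\[
\sigma_L(a_1,\dots,a_n;y):=\la\{a_1,\dots,a_n\},y\ra_{L/P}
\]
does not depend on the choice of an $n$-admissible pair $P\subset L$ with $a_1,\dots,a_n\in P$.
\end{lem}

\begin{proof}
Put $P_0=k(a_1,\dots,a_n)$. If $\trd_kP_0=n$, then $P_0\subset L$ is $n$-admissible and $P/P_0$ is finite. In this case we apply Proposition~\ref{prop:pairing}(4).

Otherwise $K_n(P_0)$ is divisible by Lemma~\ref{lem:norm}(1). Choose a lift $z$ over an extension $E/P$ of degree $m$, and put $\zeta=N_{L\otimes_PE/L}(z)$. Then $f_*\zeta=m[y]$ and $m\la\alpha,y\ra_{L/P}=\alpha\cdot\zeta$ for all $\alpha$. Let $m'$ and $\zeta'$ be obtained in the same way from a second choice $P'$. The class $m'\zeta-m\zeta'$ is killed by $f_*$. It therefore vanishes over $\ov L$, and so it is torsion. Thus the difference of the two homomorphisms on $K_n(P_0)$ is killed by a positive integer. As $K_n(P_0)$ is divisible, this difference is zero.
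\end{proof}

\subsection{Compatibility with residues}

\begin{prop}\label{prop:residue}
Let $M$ be the function field of a regular proper curve over $F$, and let $v$ be the valuation of a closed point. Let $P\subset M$ be $(n+1)$-admissible, let $\beta\in K_{n+1}(P)$, and let $y\in Y(M)$ have reduction $\ov y\in Y(\kappa(v))$.

If $v$ is trivial on $P$, then $\partial_v\la\beta,y\ra_{M/P}=0$. Otherwise write $v|_P=e\,v_0$ with $v_0$ normalized. Then $\kappa(v_0)\subset\kappa(v)$ is $n$-admissible, and
\[
\partial_v\la\beta,y\ra_{M/P}=e\,\la\partial_{v_0}\beta,\ov y\ra_{\kappa(v)/\kappa(v_0)}.
\]
\end{prop}

\begin{proof}
Choose a lift $z$ of $y$ over some $E$ and write $\beta=N_{E/P}(\xi)$. Let $w$ run through the normalized valuations above $v$ of the residue fields of $M\otimes_PE$. Write $l_w$ for the length of the corresponding local ring of $M\otimes_PE$. By \eqref{eqn:pairing} and \eqref{eqn:Leibniz},
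\begin{equation}\label{eqn:res-1}
\partial_v\la\beta,y\ra=\sum_wl_wN_{\kappa(w)/\kappa(v)}\big(\partial_w\xi\cdot s_wz\big).
\end{equation}
If $v$ is trivial on $P$, then every $w$ is trivial on $E$ and this sum is zero.

Assume now that $v$ is nontrivial on $P$. We have $\trd_k\kappa(v)=\trd_kM-1$ and $\trd_{\kappa(v_0)}\kappa(v)\le\trd_PM\le1$. It follows that $\trd_k\kappa(v_0)=\trd_kP-1$, so $v_0$ is divisorial over $k$. This gives the admissibility. It also shows that the normalization $A'$ in $E$ of the valuation ring $A$ of $v_0$ is finite and free over $A$.

Let $O$ be the valuation ring of $v$ and put $O'=O\otimes_AA'$. Each $w$ is centered at a maximal ideal $\fn$ of $O'$. This ideal lies above a maximal ideal of $A'$, whose valuation we denote by $w_0$. We have $\partial_w\xi=e(w/w_0)\,\partial_{w_0}\xi$ and $f_*s_wz=[\ov y]$. By parts (1) and (2) of Proposition~\ref{prop:pairing}, we can rewrite \eqref{eqn:res-1} as
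\begin{equation}\label{eqn:res-2}
\partial_v\la\beta,y\ra=\sum_{\fn}m_\fn\,N_{\kappa(\fn)/\kappa(v)}\la\partial_{w_0}\xi,\ov y\ra_{\kappa(\fn)/\kappa(w_0)},
\end{equation}
where $m_\fn=\sum l_w\,e(w/w_0)\,[\kappa(w):\kappa(\fn)]$, summed over the $w$ centered at $\fn$.

Let $\pi'$ be a uniformizer for $w_0$. It is not a zero divisor in $O'_\fn$, since $O'$ is flat over $A'$. Hence $m_\fn$ is the length of $O'_\fn/\pi'$ by \cite[Lemma~A.2.7 and Example~A.3.1]{Fu}. This ring is a localization of $(O/\pi O)\otimes_{\kappa(v_0)}\kappa(w_0)$, where $\pi$ is a uniformizer of $A$. The latter has a filtration with $e$ graded pieces, each isomorphic to $\kappa(v)\otimes_{\kappa(v_0)}\kappa(w_0)$. Thus $m_\fn$ is $e$ times the length of $\kappa(v)\otimes_{\kappa(v_0)}\kappa(w_0)$ at $\fn$. By Proposition~\ref{prop:pairing}(3), the right side of \eqref{eqn:res-2} equals
\[
e\sum_{w_0}\la N_{\kappa(w_0)/\kappa(v_0)}\partial_{w_0}\xi,\ov y\ra_{\kappa(v)/\kappa(v_0)}
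=e\,\la\partial_{v_0}\beta,\ov y\ra_{\kappa(v)/\kappa(v_0)}.\qedhere
\]
\end{proof}

\subsection{Construction of the inverse}

\begin{proof}[Proof of Theorem~\ref{thm:Main-2}]
The case $n=0$ is part of the hypothesis, so let $n\ge1$. Let $L/F$ be finite and let $y\in Y(L)$. We first show that the function $\sigma_L(-;y)$ of Lemma~\ref{lem:indep} factors through $K_n(L)$.

It is antisymmetric, and it vanishes if an entry is $1$ or if two entries have sum $1$. Indeed, these relations already hold in $K_n(P)$ for any $P$ containing the entries. To prove multiplicativity in the first entry, let $a,b\in L^\times$ and consider
\[
\beta=\{g,u,a_2,\dots,a_n\},\qquad g=\frac{(u-a)(u-b)}{(u-ab)(u-1)}\in L(u).
\]
As $\trd_kL(u)\le n+2$, there is an $(n+1)$-admissible pair $P\subset L(u)$ with $P$ containing the entries of $\beta$. We compute the residues of $\la\beta,y\ra_{L(u)/P}$ on $\P^1_L$ by Proposition~\ref{prop:residue}. They vanish at $0$ and $\infty$, because $g(0)=g(\infty)=1$. At any other closed point $c$, the residue is $\ord_c(g)\,\sigma_{L(c)}(u(c),a_2,\dots,a_n;y)$. The reciprocity law therefore gives
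\[
\sigma_L(a,a_2,\dots,a_n;y)+\sigma_L(b,a_2,\dots,a_n;y)=\sigma_L(ab,a_2,\dots,a_n;y).
\]
We obtain a homomorphism $\sigma_L(-;y)\colon K_n(L)\to\CH_0(X_L;K_n)$. For every $n$-admissible pair $P\subset L$, its composition with $K_n(P)\to K_n(L)$ is $\la-,y\ra_{L/P}$.

Next let $C$ be a regular proper integral curve over $L$ and let $\phi\colon C\to Y$ be an $F$-morphism. For every $\beta\in K_{n+1}(L(C))$ we have
\begin{equation}\label{eqn:recip}
\sum_{c\in C_{(0)}}N_{L(c)/L}\,\sigma_{L(c)}(\partial_c\beta;\phi(c))=0 .
\end{equation}
To see this, we may assume that $\beta$ is a symbol. Choose an $(n+1)$-admissible pair $P\subset L(C)$ with $P$ containing its entries. By Proposition~\ref{prop:residue}, the identity \eqref{eqn:recip} is the reciprocity law for $\la\beta,\phi\ra_{L(C)/P}$.

We deduce that, for every finite extension $L'/L$ and every $\alpha\in K_n(L')$,
\begin{equation}\label{eqn:norms}
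N_{L'/L}\,\sigma_{L'}(\alpha;y)=\sigma_L(N_{L'/L}\alpha;y).
\end{equation}
By transitivity we may assume that $L'=L(c)$ for a closed point $c\in\A^1_L$. By Milnor's exact sequence, some $\beta\in K_{n+1}(L(u))$ has residue $\alpha$ at $c$ and no other nonzero residue on $\A^1_L$. Then $\partial_\infty\beta=-N_{L'/L}\alpha$, and \eqref{eqn:norms} is \eqref{eqn:recip} for the constant map $y$.

We now define
\[
\sigma\colon\bigoplus_{y\in Y_{(0)}}K_n(F(y))\to\CH_0(X;K_n),\qquad
(\alpha_y)\mapsto\sum_yN_{F(y)/F}\,\sigma_{F(y)}(\alpha_y;y).
\]
Applying \eqref{eqn:recip} and \eqref{eqn:norms} to the normalizations of the curves in $Y$, we see that $\sigma$ factors through $\CH_0(Y;K_n)$. Proposition~\ref{prop:pairing}(1) gives $f_*\sigma=\mathrm{id}$. It also gives $\sigma_{F(x)}(\alpha;f(x))=\alpha\cdot[x]$ for every closed point $x\in X$ and every $\alpha\in K_n(F(x))$. Together with \eqref{eqn:norms}, this shows that $\sigma f_*=\mathrm{id}$.
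\end{proof}

\section{The comparison isomorphism and its applications}\label{sec:End}

The groups $\CH_0(-;K_n)$ commute with filtered unions of base fields. In the proofs of Theorem~\ref{thm:Main-1} and Corollary~\ref{cor:special}, we may therefore assume that $F$ is finitely generated over $k$.

\subsection{Rationally connected fibrations}

\begin{proof}[Proof of Theorem~\ref{thm:Main-1}]
An SRC fibration remains one after any extension of the base field. By Proposition~\ref{prop:fibration}, the morphism $f$ satisfies the hypothesis of Theorem~\ref{thm:Main-2}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:MRC}]
Resolve the rational map $X\dashrightarrow Y$ by a birational morphism $X'\to X$ with $X'$ smooth and projective. In characteristic zero, both $X'\to X$ and $X'\to Y$ are SRC fibrations. Apply Theorem~\ref{thm:Main-1} to each.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:one}]
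The map $g_*$ is surjective because $g$ has a rational section over every integral curve in $S$. Let $z$ be a 1-cycle with $g_*z=\sum_j\divf(h_j)$, where $h_j$ is a rational function on an integral surface $S_j\subset S$. By the case $n=1$ of Theorem~\ref{thm:Main-1}, each $h_j$ is a product of norms of functions on surfaces in $\sX$ which dominate $S_j$. Subtracting the divisors of these functions, we may assume that $g_*z=0$ as a cycle. Then $z$ has degree zero on the fiber over the generic point of every integral curve in $S$. By the case $n=0$, it is rationally equivalent to a cycle supported on closed fibers.
\end{proof}

\subsection{Special fibers}

\begin{proof}[Proof of Corollary~\ref{cor:special}]
By Theorem~\ref{thm:Main-2}, it suffices to show that $\deg\colon\CH_0(X_L)\to\Z$ is bijective for every one-dimensional field $L\supset F$. As in Proposition~\ref{prop:absolute}, it is enough to check that $X(L)$ is nonempty and that any two points $x,y\in X(L)$ are rationally equivalent.

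The field $L$ is the function field of a smooth affine curve, or a point, over an algebraically closed field $\kappa$. We have $k\subset\kappa$, since $k^\times$ is divisible. Let $A'\supset A$ be a complete discrete valuation ring with the same uniformizer and with residue field $\kappa$. Lift the curve, or the point, to a smooth $A'$-scheme. Let $O$ be its Henselization at the generic point of the special fiber. By smoothness, the given $L$-point of $S$ lifts to an $O$-point, and $x,y$ lift to sections of the resulting scheme $\sX_O$.

For the ring of integers $A''$ of a finite extension of $\operatorname{Frac}(A')$, the ring $O''=O\otimes_{A'}A''$ is a discrete valuation ring with residue field $L$. The union of the fields $\operatorname{Frac}(O'')$ has transcendence degree at most one over an algebraically closed field, and the generic fiber of $\sX_O$ is an SRC variety. For large $A''$, it therefore has a point over $\operatorname{Frac}(O'')$. By Theorem~\ref{thm:Main-1}, we may also assume that the lifts of $x$ and $y$ are rationally equivalent over this field. Specializing to $L$ proves both assertions.
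\end{proof}

\end{document}
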